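\documentclass{amsart}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}{Remark}
\numberwithin{equation}{section}

\newcommand{\ff}{\varphi}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\rd}{\mathbb{R}^d}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\TT}{\mathcal{T}}
\newcommand{\br}{\bar\rho}
\newcommand{\bj}{\mathsf{j}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}

\title[Quasicrystals for the nonlocal Cahn-Hilliard-Oono energy]
{Quasicrystals and generic aperiodicity for the nonlocal Cahn-Hilliard-Oono energy}
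\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
In the nonlocal Cahn-Hilliard-Oono model an attractive interaction kernel competes with a Coulomb repulsion. Such a competition is commonly expected to produce periodic ground states. We show that this can fail in dimensions two and three, even for nonnegative radial kernels. For the double obstacle potential and any finite set of matching rules which admits a tiling, we construct a rapidly decreasing radial kernel whose ground states reproduce exactly the tilings allowed by the rules, for a whole interval of compositions. In particular, we obtain an isotropic energy with a single order parameter all of whose ground states are Penrose quasicrystals, with Bragg peaks at the vertices of a regular decagon. Then we turn to the quartic potential and we prove that, for a generic nonnegative radial kernel in $W^{1,1}$, no inhomogeneous ground state is periodic or even quasiperiodic.
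\end{abstract}

\maketitle

\section{Introduction}

When the two components of a binary mixture are chemically bound to each other, as in a diblock copolymer melt, or are converted into each other by a reaction, phase separation stops at a finite length scale and a pattern forms. Let $\ff$ be the difference of the concentrations and let $m\in(-1,1)$ be its mean value. A standard description of this process is the Cahn-Hilliard-Oono (CHO) equation (see \cite{BO,GDM,OK})
\begin{equation}\label{CHO}
\ff_t+\sigma(\ff-m)=\Delta\mu ,\qquad \sigma>0 .
\end{equation}
In the classical model $\mu=F'(\ff)-\eps^2\Delta\ff$, where $F$ is a double well potential. Two usual choices are the quartic potential and the double obstacle potential,
\begin{equation}\label{pot}
F_q(s)=\frac14(s^2-1)^2,\qquad
F_o(s)=\begin{cases}\frac12(1-s^2)&\text{if }|s|\le1,\\ +\infty&\text{otherwise.}\end{cases}
\end{equation}
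The latter is the zero temperature limit of the logarithmic potential (see \cite{BE}).

The microscopic derivation of Giacomin and Lebowitz \cite{GL} yields a convolution operator in place of the Laplacian. For this reason Della Porta and Grasselli \cite{DG} introduced the nonlocal CHO equation, namely \eqref{CHO} with
\[
\mu=a\ff-J*\ff+F'(\ff),\qquad a=\int J ,
\]
and proved, for regular potentials, that it is well posed and has a global attractor. On a flat torus $\Omega$ this equation is the $H^{-1}$ gradient flow of
\begin{equation}\label{energy}
\int_\Omega\Bigl(F(\ff(x))+\frac14\int_{\rd}J(y)\bigl(\ff(x+y)-\ff(x)\bigr)^2dy+\frac\sigma2|\nabla v(x)|^2\Bigr)dx,
\end{equation}
where $-\Delta v=\ff-m$. Here we ask which patterns this energy selects in a large sample. If $J\ge0$ is radial, then \eqref{energy} contains only an isotropic attraction and a Coulomb repulsion. Must there be a periodic ground state?

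For the classical model the answer is expected to be positive. M\"uller \cite{Mu} proved it in one dimension for $m=0$ and small $\eps$. For the sharp interface version, Alberti, Choksi and Otto \cite{ACO} showed that minimizers distribute their energy uniformly, and Reggiani \cite{Re} has recently established the global minimality of lamellae for the symmetric problem when $2\le d\le7$. Exact stripes have also been obtained for other isotropic competing interactions (see \cite{DR}).

On the other hand, approximate calculations and simulations indicate that isotropic interactions with more than one length scale can favor quasicrystals (see \cite{ARK,BEL,LP}), and quasicrystalline order has been observed in a diblock copolymer melt \cite{GLB}. Rigorous results are scarce. Quasipatterns solving the Swift-Hohenberg equation were constructed in \cite{BIS}, but as critical points, with no claim of minimality. Radin \cite{Ra1,Ra2} used aperiodic tilings to build lattice and particle models without periodic ground states. We are not aware of a proof that an isotropic free energy with one scalar order parameter and a radial pair kernel can have only quasicrystalline ground states. The difficulty is that such an energy has no labels or orientations with which to encode a tiling. It only sees distances.

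We give a negative answer to the above question in two ways, for $d=2,3$.

The main result, Theorem \ref{tilings}, concerns $F_o$. Given a finite set of polyhedral tiles with matching rules, we find a nonnegative, radial, rapidly decreasing kernel for which every ground state consists of round droplets placed exactly at marked points of a tiling obeying the rules. This holds for all $m$ in an interval. For Penrose tiles, every ground state has ten Bragg peaks of almost maximal intensity at the vertices of a regular decagon, and no ground state has a period (Corollary \ref{penrose}).

The second result, Theorem \ref{generic}, shows that loss of periodicity does not require a specially designed kernel. It applies to $F_q$ and to the nonnegative radial kernels in $W^{1,1}$, the space used in \cite{DG}. For a generic such kernel, in the sense of Baire, no ground state is periodic or quasiperiodic unless it is homogeneous.

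Several ingredients have their origin elsewhere. Encoding tilings in an energy is the idea of \cite{Ra1,Ra2}. Splitting an interaction into a nonnegative and a positive definite part is the basis of linear programming bounds \cite{CK}, and interactions with compactly supported Fourier transform were exploited in \cite{Su}. That a spectral gap at the origin excludes large holes was shown in \cite{GhL,ZST}. Our weights come from an iteration used in irregular sampling \cite{FG}. The recovery of a generic configuration from unlabeled distances goes back to \cite{BK,GTT}. We need a version for unknown infinite sets in which distances may be repeated or omitted. Finally, generic properties of long range lattice interactions were studied in \cite{DvE,MR,So}. In contrast to those works, we may only perturb a radial pair kernel, so a crystal can respond to the perturbation by straining.

Ground states are defined in Section \ref{GS}. The two theorems are proven in Sections \ref{TIL} and \ref{GEN}, which are independent of each other. We point out that the kernel in Theorem \ref{tilings} is tuned and that $m$ is close to $-1$ there, while the perturbations in Theorem \ref{generic} are small only in norms with a mild weight at infinity. Whether quasicrystalline ground states occur for a smooth potential and an open set of finite range kernels remains open.

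\section{Nonlocal CHO energy: Ground states}\label{GS}

\subsection{Notation}
We write $B_r(x)$ for open balls, $B_r=B_r(0)$, and $\hat f(k)=\int f(x)e^{-ik\cdot x}dx$. The norm and the scalar product of $L^2(\rd)$ are $\|\cdot\|$ and $(\cdot,\cdot)$. Supports are essential supports. The constant $C$ may change from line to line.

As is customary in infinite volume, a \emph{state} is a translation invariant probability measure $\PP$ on $L^4_{loc}(\rd)$ with $\langle\ff^4\rangle<\infty$. Here $\langle g\rangle=\E\int_{(0,1)^d}g$ is the mean value of a stationary field $g$. The \emph{spectral measure} of $\PP$ is the finite nonnegative measure $\nu$ defined by
\[
\Gamma(y):=\bigl\langle(\ff-m)(\ff(\cdot+y)-m)\bigr\rangle=\int e^{ik\cdot y}\,d\nu(k).
\]
Its atoms are the \emph{Bragg peaks}. The \emph{homogeneous} state is $\ff\equiv m$. A state is \emph{quasiperiodic} if it is the law of $x\mapsto U(\theta+\mathsf Kx)$, where $U\in L^4(\mathbb T^N)$, $\mathsf K$ is a real $N\times d$ matrix, and $\theta$ is uniformly distributed on $\mathbb T^N=(\R/2\pi\Z)^N$. \emph{Periodic} states correspond to $N=d$ and $\mathsf K$ invertible.

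\subsection{Assumptions and statements}
We assume the following.
\begin{description}
\item[(H0)] $d\in\{2,3\}$, $\sigma>0$ and $m\in(-1,1)$.
\item[(H1)] $J\in W^{1,1}(\rd)$ is radial and nonnegative.
\item[(H2)] $F$ is one of the potentials \eqref{pot}, and $a=\int J>1$.
\end{description}

\begin{remark}
Assumption (H2) is the condition $F''+a\ge c_0>0$ of \cite{DG}, which makes the nonlocal equation parabolic.
\end{remark}

\begin{definition}
The energy density of a state is
\begin{equation}\label{dens}
\EE_J(\PP)=\langle F(\ff)\rangle+\frac12\int L\,d\nu,\qquad L(k)=a-\hat J(k)+\frac{\sigma}{|k|^2},
\end{equation}
with $L(0)=+\infty$. We set $e(J)=\inf\EE_J$. A \emph{ground state} is a state attaining $e(J)$.
\end{definition}

Finite energy forces $\nu\{0\}=0$, hence $\langle\ff\rangle=m$. For a periodic state, \eqref{dens} is the energy \eqref{energy} divided by $|\Omega|$. The next statement shows that ground states describe the minimizers of \eqref{energy} in large samples.

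\begin{proposition}\label{limit}
Let (H0)-(H2) hold. Then every minimizing sequence of states has a subsequence which converges to a ground state, weakly as measures on $H^{-1}_{loc}(\rd)$. Moreover, the least energy density among $\ell\Z^d$-periodic states tends to $e(J)$ as $\ell\to\infty$.
\end{proposition}

\subsection{Proof of Proposition \ref{limit}}
Since $L\ge0$, the mean $\langle\ff^4\rangle$ is bounded along a minimizing sequence. Thus the sequence is tight on $H^{-1}_{loc}$ and a subsequence converges to a state. By uniform integrability, the covariances of $f*(\ff-m)$, $f\in C_c^\infty$, converge. Hence the spectral measures converge against continuous functions vanishing at infinity. Now
\[
\EE_J=\Bigl\langle F(\ff)+\frac a2(\ff-m)^2\Bigr\rangle-\frac12\int\hat J\,d\nu+\frac\sigma2\int|k|^{-2}d\nu .
\]
The first term is lower semicontinuous by convexity, the second converges, and the third is lower semicontinuous. So the limit is a ground state.

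Take now a ground state and $\chi\in C_c^\infty((0,1)^d)$ with $0\le\chi\le1$. Let $u_\ell$ be the $\ell\Z^d$-periodic extension of $\chi(x/\ell)(\ff(x)-m)$. Its $n$-th Fourier coefficient has mean square $\int|\hat\chi(2\pi n-\ell k)|^2d\nu(k)$. For $k\ne0$ we have
\[
\sum_{n\neq0}L(2\pi n/\ell)\,|\hat\chi(2\pi n-\ell k)|^2\to\|\chi\|^2L(k).
\]
The sum is at most $C(1+|k|^{-2})$, because $|\ell k|^2\le C|n|^2(1+|2\pi n-\ell k|^2)$ for $n\neq0$. Since $\nu\{0\}=0$, the average $\bar u_\ell$ tends to $0$ in $L^2(\PP)$, and then in $L^4(\PP)$ by uniform integrability. We use the competitor $m+t_\ell(u_\ell-\bar u_\ell)$. Here $t_\ell=1$ for $F_q$, while for $F_o$ we take $t_\ell=(1+|\bar u_\ell|/(1-|m|))^{-1}$, which keeps the values in $[-1,1]$. By dominated convergence, its expected energy density has upper limit at most
\[
\int_{(0,1)^d}\bigl\langle F(m+\chi(y)(\ff-m))\bigr\rangle\,dy+\frac{\|\chi\|^2}2\int L\,d\nu .
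\]
We conclude by letting $\chi\uparrow1$. \qed

\section{Double obstacle potential: Tilings as ground states}\label{TIL}

\subsection{Assumptions and statements}
Our data are the following.
\begin{description}
\item[(T1)] A finite family of convex polytopes $t_i\subset\rd$ with nonempty interior. A \emph{tile} is a translate $t_i+b$ carrying the label $i$.
\item[(T2)] A list, finite up to translations, of \emph{allowed pairs} of tiles. The two tiles of such a pair intersect in a common proper nonempty face.
\item[(T3)] There exists a \emph{legal tiling}, that is, a covering of $\rd$ by tiles in which any two distinct intersecting tiles form an allowed pair.
\end{description}
Different orientations of one shape are listed as different $t_i$. Penrose rhombi with their arrow rules \cite{dB}, the icosahedral rhombohedra with the rules of \cite{Ka}, and every set of Wang tiles which tiles the plane are examples. The legal tilings form a compact space on which translations act continuously, so this space carries an invariant probability measure.

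A system of \emph{marks} is a choice of finite sets $M_i\subset\operatorname{int}t_i$. For a tiling $\TT$ we set $Y(\TT)=\bigcup_{t_i+b\in\TT}(M_i+b)$.

\begin{theorem}\label{tilings}
Let $d\in\{2,3\}$, $F=F_o$, and let (T1)-(T3) hold. There exist marks and numbers $s>0$, $\sigma_0>0$, $m_0\in(-1,1)$ with the following property. For every $\sigma\in(0,\sigma_0)$ there is a kernel $J$ satisfying (H1)-(H2), smooth away from the origin and rapidly decreasing with all its derivatives, such that for all $m\in(-1,m_0)$:
\begin{enumerate}
\item[(i)] For every ground state and almost every $\ff$ there are a legal tiling $\TT$, a matrix $Q\in O(d)$ and a set $Y\subset Q\,Y(\TT)$, meeting every tile of $Q\TT$, such that
\[
\supp(1+\ff)=\bigcup_{y\in Y}\overline{B_s(y)}\qquad\text{(disjoint union)}.
\]
Every period of $\ff$ is a period of $Q\TT$.
\item[(ii)] Conversely, to each legal tiling $\TT$ there corresponds a Lipschitz function $\ff_\TT$ of this form, with $Y=Y(\TT)$. The map $\TT\mapsto\ff_\TT$ commutes with translations and sends every invariant probability measure on legal tilings to a ground state.
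\end{enumerate}
\end{theorem}

Thus a periodic ground state exists if and only if the rules admit a periodic tiling.

\begin{corollary}\label{penrose}
Let $d=2$, $F=F_o$, $\sigma>0$ and $\eps\in(0,1)$. There are a kernel $J$ with the regularity and decay stated in Theorem \ref{tilings}, satisfying (H1)-(H2), and a number $m_0>-1$, such that the following holds for all $m\in(-1,m_0)$. In every ground state, almost every $\ff$ is supported on a Penrose tiling in the sense of (i), has no nonzero period, and satisfies
\begin{equation}\label{bragg}
\liminf_{R\to\infty}\Bigl|\frac1{|B_R|}\int_{B_R}\ff(x)e^{-ik\cdot x}dx\Bigr|\ge(1-\eps)(1+m)
\end{equation}
at the ten vertices $k$ of a regular decagon centered at the origin.
\end{corollary}

\begin{remark}
Since $\ff\ge-1$, the left-hand side of \eqref{bragg} cannot exceed $1+m$. By Proposition \ref{limit}, for this kernel every periodic pattern has strictly larger energy density than some other periodic pattern. We do not claim uniqueness: the positions of the droplets are rigid, but their masses may vary.
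\end{remark}

\begin{remark}
Replace $F_o$ by the logarithmic potential at temperature $\theta$, and $J$ by another kernel $J'$, for instance a smooth compactly supported one. The energy densities change uniformly by $O(\theta+\|J'-J\|_{L^1})$. By Proposition \ref{limit}, as this quantity tends to zero the ground states can only accumulate at those of Theorem \ref{tilings}.
\end{remark}

We will write the energy as a constant plus three nonnegative terms. The first fixes the shape of the droplets. The second forbids all but finitely many short distances between them. The third, which comes from the Coulomb interaction, forbids large holes. We begin by showing that the last two constraints force a tiling.

\subsection{Recovering a tiling from distances}
Let $\mathcal A$ be the finite set of triples $(i,j,b)$ such that $t_i$ and $t_j+b$ are either the same tile or an allowed pair. We fix $r_0>0$ so small that:
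\begin{enumerate}
\item[(a)] disjoint tiles of a legal tiling are at distance larger than $r_0$;
\item[(b)] a sum of three vectors $b$ occurring in $\mathcal A$ is either zero or longer than $3r_0$;
\item[(c)] if $T,T'$ is an allowed pair and $z$ is the barycenter of a facet of $T$, then either $z\in T'$ or $\dist(z,T')>r_0$.
\end{enumerate}
Condition (a) can be met because the tiles intersecting a given tile cover a neighborhood of it and form one of finitely many configurations. Note that the set of vectors $b$ is symmetric and contains $0$.

We index the marks by $\alpha$, writing $p_\alpha\in M_{i_\alpha}$ for their positions. We call the marks \emph{generic} if the coordinates of all the $p_\alpha$ are algebraically independent over the field generated by the coordinates of the vectors $b$. Generic systems are dense. Two marks $\alpha\ne\alpha'$ form an \emph{edge} if, for some $(i_\alpha,i_{\alpha'},b)\in\mathcal A$, the vector
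\[
v_{\alpha\alpha'}=p_{\alpha'}+b-p_\alpha
\]
is shorter than $r_0$. By (b) this vector is unique, $v_{\alpha'\alpha}=-v_{\alpha\alpha'}$, and
\begin{equation}\label{cocycle}
v_{\alpha\alpha'}+v_{\alpha'\alpha''}=v_{\alpha\alpha''}
\end{equation}
whenever the three pairs are edges. Let $D\subset(0,r_0)$ be the finite set of the lengths $|v_{\alpha\alpha'}|$. By (a), every distance smaller than $r_0$ between distinct points of $Y(\TT)$ belongs to $D$. For generic marks, different edges have different lengths, and any $d$ or fewer of the vectors $v_{\alpha\alpha'}$ with the same $\alpha$ are linearly independent.

The essential point of the next result is that $R_0$ does not depend on the marks.

\begin{proposition}\label{rigid}
There is $R_0>0$, depending only on the tiles and the rules, such that the following holds for any generic marks. Let $Y\subset\rd$ meet every open ball of radius $R_0$, and suppose that $|y-y'|\in D$ whenever $y,y'\in Y$ and $0<|y-y'|\le r_0/2$. Then $Y\subset Q\,Y(\TT)$ for some $Q\in O(d)$ and some legal tiling $\TT$. Moreover, $Y$ meets every tile of $Q\TT$, and every period of $Y$ is a period of $Q\TT$.
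\end{proposition}

\begin{proof}
We call \emph{frame} a finite subset of $Y$ with at least $d+3$ points and diameter at most $r_0/2$, which affinely spans $\rd$ and whose mutual distances are all different.

\emph{Step 1. For a frame $\{y_1,\dots,y_n\}$ there are unique marks $\alpha_1,\dots,\alpha_n$ and a unique $Q\in O(d)$ such that $y_j-y_i=Qv_{\alpha_i\alpha_j}$ for $i\ne j$.}

Let $\mathsf e(ij)$ be the edge of length $|y_i-y_j|$. The map $\mathsf e$ is injective. We regard the squared length $\ell_{ij}$ of $\mathsf e(ij)$ as a polynomial in $p=(p_\alpha)$, and put $\ell_{ii}=0$. Consider the matrix
\[
G_{ij}(p)=\tfrac12(\ell_{1i}+\ell_{1j}-\ell_{ij}),\qquad 2\le i,j\le n .
\]
At the actual marks it is the Gram matrix of the vectors $y_i-y_1$, and so it has rank $d$. By genericity its minors of order $d+1$ vanish identically in $p$. Write $G$ in block form with respect to its range and kernel at the actual marks. The Schur complement of the invertible block vanishes for nearby $p$. Differentiating, we see that every first derivative of $G$ vanishes as a quadratic form on the kernel.

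If $\sum\lambda_i=0$ and $\sum\lambda_iy_i=0$, then $(\lambda_i)_{i\ge2}$ lies in this kernel and $\sum_{i,j\ge2}\lambda_i\lambda_jG_{ij}=-\sum_{i<j}\lambda_i\lambda_j\ell_{ij}$ identically. Therefore
\begin{equation}\label{stress}
\sum_{i<j}\lambda_i\lambda_j\nabla_{p_\alpha}\ell_{ij}=0\qquad\text{for every mark }\alpha .
\end{equation}
Here $\nabla_{p_\alpha}\ell_{ij}=-2v_{\alpha\alpha'}$ if $\mathsf e(ij)=\{\alpha,\alpha'\}$, and it is zero if $\alpha\notin\mathsf e(ij)$.

Any $d+2$ points of the frame support a nonzero such $\lambda$. Consider the nonempty graph formed by the edges $\mathsf e(ij)$ with $\lambda_i\lambda_j\ne0$. By \eqref{stress} and linear independence, all its vertices have degree at least $d+1$. It has at most $\binom{d+2}2$ edges, so it is a complete graph on $d+2$ vertices. Thus $\mathsf e$ maps the pairs in any set of $d+2$ points onto a complete graph.

Since $n\ge d+3$, a triple is the intersection of the sets of $d+2$ points containing it. As $\mathsf e$ is injective and intersections of complete graphs are complete, $\mathsf e$ maps triangles to triangles. For fixed $i$, the $n-1\ge4$ edges $\mathsf e(ij)$ therefore intersect pairwise, and so they have a unique common vertex $\alpha_i$. We have $\alpha_i\neq\alpha_j$, since the three sides of a triangle have no common vertex. Hence $\mathsf e(ij)=\{\alpha_i,\alpha_j\}$. By \eqref{cocycle}, the points $0,v_{\alpha_1\alpha_2},\dots,v_{\alpha_1\alpha_n}$ have the same mutual distances as $y_1,\dots,y_n$. This gives $Q$, which is unique because the frame spans $\rd$. By uniqueness, a frame contained in another one inherits its marks and its matrix.

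\emph{Step 2. Global labels.} There is $C_d\ge1$ with the following property. Let $A\subset Y$ be nonempty, with at most $2d+10$ points and $\diam A\le h$, where $h\ge R_0$. Then there is a set $B\subset Y\setminus A$ of $d+3$ points, affinely spanning $\rd$, such that $\diam(A\cup B)\le C_dh$ and each distance in $A\cup B$ involving a point of $B$ occurs only once.

Indeed, we add the points one at a time. The new point must be farther from the current set than the diameter of that set. It must avoid the bisecting hyperplanes of all current pairs. During the first $d+1$ steps it must also avoid a hyperplane containing the points added so far. Let $h'\ge h$ bound the current diameter. Among the centers in a ball of radius $Ch'$ around a current point, those whose ball of radius $R_0$ contains a forbidden point occupy a volume $O(C^{d-1}h'^d)$. For $C$ large, some ball of radius $R_0$ contains no forbidden point, and it meets $Y$. This proves the property.

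Set $r_1=r_0/(4C_d^2)$. By convexity there is $\kappa\in(0,1]$ such that $T\cap B_r(z)$ contains a ball of radius $\kappa r$ for every tile $T$, $z\in T$ and $r\le r_0$. We choose
\[
R_0=\kappa r_1/4 .
\]
Call a frame \emph{small} if it has at most $d+5$ points and diameter at most $C_dr_1$. Any two points of $Y$ at distance at most $r_1$ lie in a small frame. Suppose that two small frames $A,A'$ share a point $y$, and take $B$ as above for $A\cup A'$, with $h=2C_dr_1$. Then $A\cup B$ and $A'\cup B$ are frames, and both contain the frame $B\cup\{y\}$. So $A$ and $A'$ have the same matrix and give the same mark to $y$. Any two points of $Y$ are joined by a chain in $Y$ with steps at most $r_1$. We obtain one matrix $Q$ and marks $\alpha(y)$, $y\in Y$, such that
\begin{equation}\label{labels}
y'-y=Qv_{\alpha(y)\alpha(y')}\qquad\text{if }0<|y-y'|\le r_1 .
\end{equation}
We may assume from now on that $Q=I$.

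\emph{Step 3. The tiling.} Let $T(y)=t_{i_{\alpha(y)}}+y-p_{\alpha(y)}$, a tile containing $y$ in its interior, and let $\TT=\{T(y):y\in Y\}$. By \eqref{labels}, if $|y-y'|\le r_1$ then $T(y)$ and $T(y')$ coincide or form an allowed pair. If in addition $y'\in T(y)$, they must coincide.

Every point of a tile $T\in\TT$ is within $r_1/4$ of $Y\cap T$. Following segments in $T$, we can thus join any two points of $Y\cap T$ by a chain in $Y\cap T$ with steps at most $r_1$. Hence $T(y)=T$ for all $y\in Y\cap T$. If distinct $T,T'\in\TT$ share a point $z$, we pick points of $Y\cap T$ and $Y\cap T'$ within $r_1/4$ of $z$, and we see that $T,T'$ is an allowed pair. In particular, $\TT$ is locally finite.

Let now $z$ be the barycenter of a facet of $T\in\TT$. There are $y\in Y\cap T$ and $y'\in Y\setminus T$, both within $r_1/2$ of $z$. Then $T,T(y')$ is an allowed pair, and by (c) these tiles share the facet. Consequently, the boundary of the closed set $\bigcup\TT$ lies in a locally finite union of faces of codimension two. Such a union does not disconnect $\rd$, so $\TT$ covers $\rd$. Thus $\TT$ is legal and $Y\subset Y(\TT)$. Finally, a period of $Y$ maps small frames to small frames, hence preserves the labels and $\TT$.
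\end{proof}

\subsection{Droplets}
The next lemma provides droplets which cost no energy, whatever their mass.

\begin{lemma}\label{drop}
There are a radial $W\in C_c^\infty(\rd)$ and a Lipschitz function $\phi\ge0$, with $\int\phi=1$ and $\supp\phi=\overline{B_1}$, such that
\begin{equation}\label{copos}
\|f\|^2\ge(f,W*f)\qquad\text{for all }0\le f\in L^2(\rd),
\end{equation}
with equality for $f=\phi$. If equality holds for some $f\neq0$ with $\diam\supp f\le2$, then $\supp f$ is a closed ball of radius $1$.
\end{lemma}

\begin{proof}
Set $\lambda_0=|B_{1/4}|/2$ and fix $H>|B_1|/\lambda_0$. Take a radial $W\in C_c^\infty$, nonincreasing in $|x|$ for $|x|\le6$, such that $W\le1$ and
\[
W\ge\tfrac12\ \text{ if }|x|\le\tfrac12,\qquad W\le0\ \text{ if }|x|\ge1,\qquad W\le-H\ \text{ if }2\le|x|\le6 .
\]
Let $\lambda_R$ be the maximum of $(f,W*f)$ over $f\ge0$ with $\|f\|\le1$ and $\supp f\subset\overline{B_R}$. It exists because the convolution is compact on $L^2(B_R)$. We have $\lambda_R\le|B_R|$. Testing with the indicator function of $B_{1/4}$ gives $\lambda_R\ge\lambda_0$ for $R\ge1$.

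For $R\ge1$, a maximizer satisfies $\lambda_Rf=(W*f)_+$ on $\overline{B_R}$. We normalize it so that $\max f=f(x_0)=1$. The equation at $x_0$ gives $\int_{B_1(x_0)}f\ge\lambda_0$. Therefore
\[
W*f(x)\le|B_1|-H\lambda_0<0\qquad\text{if }3\le|x-x_0|\le5,
\]
and $f$ vanishes on this annulus. Let $f_1$ be the restriction of $f$ to $B_3(x_0)$. Since $(f_1,W*(f-f_1))\le0$, we get $\lambda_R\|f_1\|^2=(f_1,W*f)\le(f_1,W*f_1)$. Hence $\lambda_R\le\lambda_3=:\lambda$ for all $R$. By density, $(f,W*f)\le\lambda\|f\|^2$ for all $0\le f\in L^2$.

Let $r_*=\inf\{r:\lambda_r=\lambda\}\in(0,3]$. A weak limit of maximizers gives an optimizer $\phi\neq0$ supported in $\overline{B_{r_*}}$. It satisfies $\lambda\phi=(W*\phi)_+$ in $\rd$, so it is Lipschitz.

Let $f\neq0$ be any optimizer with $\diam\supp f\le2r_*$. By the isodiametric inequality, its symmetric decreasing rearrangement $f^*$ is supported in $\overline{B_{r_*}}$. On $B_6$ the kernel $W$ is a constant plus a nonnegative radially nonincreasing function, so by the Riesz rearrangement inequality \cite{LL} $f^*$ is an optimizer too. The minimality of $r_*$ gives $|\supp f|\ge|B_{r_*}|$. Among compact sets of diameter at most $2r_*$, only the balls of radius $r_*$ have this volume (see \cite{BZ}). It remains to rescale so that $\lambda=r_*=1$ and to normalize $\phi$.
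\end{proof}

We write $W_s=s^{-d}W(\cdot/s)$ and $\phi_s=s^{-d}\phi(\cdot/s)$, and we fix $R_W$ such that $\supp W\subset B_{R_W}$.

\subsection{Proof of Theorem \ref{tilings}}
The proof has four parts. We choose the length scales, define the kernel, exhibit ground states and, finally, describe all of them.

\subsubsection{Length scales}\label{scales}
Let $R_0$ be given by Proposition \ref{rigid}. We choose $K>0$ and a radial Schwartz function $\omega\ge0$ such that
\begin{equation}\label{omega}
\int\omega=1,\quad\int|x|^2\omega<\frac{R_0^2}4,\quad\hat\omega>0\ \text{ in }B_K,\quad\hat\omega=0\ \text{ outside }B_K .
\end{equation}
It suffices to square the inverse Fourier transform of a smooth radial function which is positive in a ball and zero outside, and then to normalize and dilate. Let $\eta$ be a real Schwartz function with $\hat\eta=1$ on $B_K$. We fix $\delta>0$ such that
\begin{equation}\label{delta}
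\int\sup_{|h|\le\delta}|\eta(x+h)-\eta(x)|\,dx\le\frac13 .
\end{equation}
Next we take any generic marks such that each point of $t_i$ is within $\delta$ of $M_i$. Finally, we take any $s\in(0,R_0/2)$ so small that the elements of $D\cup\{0,r_0\}$ differ from each other by more than $(R_W+8)s$. In particular, $4s<r_0/2$.

Let $V\ge0$ be a smooth radial function which is positive exactly on the open set
\begin{equation}\label{V}
\bigl\{x:\ |x|<r_0-2s,\ \ \dist(|x|,D\cup\{0\})>2s\bigr\}.
\end{equation}

\subsubsection{The kernel}
Let $\mathsf G$ be the radial fundamental solution of $-\Delta$. By Newton's theorem,
\[
N(x):=\mathsf G(x)-\mathsf G*\omega(x)=\int_{|y|>|x|}\bigl(\mathsf G(x)-\mathsf G(y)\bigr)\omega(y)\,dy\ge0 .
\]
This function is radial, belongs to $W^{1,1}$, and is smooth away from the origin and rapidly decreasing with its derivatives. Moreover, $\hat N=(1-\hat\omega)/|k|^2$. We set $\sigma_0=1/\int N$ and fix $\sigma\in(0,\sigma_0)$.

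Since $\omega(0)>0$, a multiple $P$ of a wide dilate of $\omega$ satisfies $P\ge|W_s|+V$ and $\supp\hat P\subset\overline{B_{K/2}}$. For small $c_0,\eps>0$ we define
\begin{equation}\label{J}
J=c_0(W_s-V+P)+\sigma N+\gamma\,\eps^d\omega(\eps\,\cdot),
\end{equation}
where $\gamma$ is determined by $\int J=1+c_0$. If $c_0$ is small, then $\gamma\in(0,2)$. So $J$ satisfies (H1)-(H2) and has the required regularity and decay. Taking $c_0$ and $\eps$ small enough, we also have
\begin{equation}\label{Lambda}
\frac{\sigma\hat\omega(k)}{3|k|^2}\le\Lambda(k):=\frac{\sigma\hat\omega(k)}{|k|^2}-c_0\hat P(k)-\gamma\hat\omega(k/\eps)\le\frac{\sigma\hat\omega(k)}{|k|^2}.
\end{equation}

Consider a state of finite energy and set $\rho=1+\ff\in[0,2]$, $\br=1+m$. Then $F_o(\ff)=\rho-\rho^2/2$, and $\langle\rho\,f*\rho\rangle=\br^2\hat f(0)+\int\hat f\,d\nu$ for even $f\in L^1$. Hence
\[
\EE_J=\br+\frac{c_0}2\langle\rho^2\rangle-\frac12\langle\rho\,J*\rho\rangle+\frac\sigma2\int|k|^{-2}d\nu .
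\]
Inserting \eqref{J}, we obtain
\begin{equation}\label{split}
\EE_J=e_0+\frac{c_0}2\langle\rho^2-\rho\,W_s*\rho\rangle+\frac{c_0}2\langle\rho\,V*\rho\rangle+\frac12\int\Lambda\,d\nu,
\end{equation}
where $e_0=\br-\frac12\br^2\bigl(c_0\int P+\sigma\int N+\gamma\bigr)$ does not depend on the state. The other three terms are nonnegative. For the first one, apply \eqref{copos}, rescaled, to the restriction of $\rho$ to $B_R$, divide by $|B_R|$, take expectations and let $R\to\infty$.

\subsubsection{Proof of (ii)}
Let $\TT$ be a legal tiling. The Voronoi cells $C_y$, $y\in Y(\TT)$, satisfy $C_y\subset\overline{B_\delta(y)}$. For $g\in L^\infty(\rd)$ we set
\[
Sg=\sum_{y\in Y(\TT)}\Bigl(\int_{C_y}g\Bigr)\boldsymbol\delta_y,\qquad \mathcal Rg=\eta*(Sg-g),
\]
where $\boldsymbol\delta_y$ is the Dirac mass. By \eqref{delta}, $\mathcal R$ has norm at most $1/3$ on $L^\infty$. So $g=(I+\mathcal R)^{-1}1$ takes values in $[1/2,3/2]$, and
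\[
Sg-1=(Sg-g)-\eta*(Sg-g).
\]
Thus the Fourier transform of $Sg-1$ vanishes in $B_K$. We define
\[
\rho_\TT=\br\,\phi_s*Sg,\qquad\ff_\TT=\rho_\TT-1 .
\]
The function $\rho_\TT$ is a sum of positive multiples of $\phi_s(\cdot-y)$, whose supports are more than $R_Ws$ apart. It is bounded by $\frac32\br|B_\delta|\max\phi_s$. We choose $m_0\in(-1,1)$ so that this is at most $2$ for $m<m_0$.

The map $\TT\mapsto\ff_\TT$ is Borel and commutes with translations, so it sends an invariant measure to a state. For this state $\nu(B_K)=0$. Hence it has finite energy, and $\int\Lambda\,d\nu=0$ by \eqref{Lambda}. The distance between two different centers lies in $D\cup[r_0,\infty)$, so $\rho_\TT\,V*\rho_\TT=0$ by \eqref{V}. Lastly, $\rho_\TT^2-\rho_\TT\,W_s*\rho_\TT$ has zero integral over each droplet by Lemma \ref{drop}. Its integral over $B_R$ is then $O(R^{d-1})$ and its mean value is zero. By \eqref{split} this state is a ground state, and $e(J)=e_0$.

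\subsubsection{Proof of (i)}
In any ground state the three nonnegative terms in \eqref{split} vanish. The following statements hold almost surely. Let $\Sigma=\supp\rho$.

\emph{No holes.} By \eqref{Lambda}, $\nu(B_K)=0$. If $f$ is a Schwartz function and $\hat f=0$ outside $B_K$, then $\langle|f*(\rho-\br)|^2\rangle=\int|\hat f|^2d\nu=0$. By continuity,
\begin{equation}\label{neutral}
f*\rho\equiv\br\int f .
\end{equation}
We take $f=(R_0^2/4-|x|^2)\,\omega$. Its integral is positive by \eqref{omega}, and $f\le0$ outside $B_{R_0/2}$. Hence $\Sigma$ meets every open ball of radius $R_0/2$.

\emph{Droplets.} Since $\langle\rho\,V*\rho\rangle=0$, no difference of two points of $\Sigma$ lies in the open set \eqref{V}. In particular, two points of $\Sigma$ are at distance either at most $2s$ or more than $(R_W+6)s$. So $|x-y|\le2s$ is an equivalence relation on $\Sigma$. Its classes $\Sigma_j$ are compact, have positive measure and diameter at most $2s$, and are more than $R_Ws$ apart.

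Let $\rho_j$ be the restriction of $\rho$ to $\Sigma_j$ and let $q=\rho^2-\rho\,W_s*\rho$. Then
\[
\int_{\Sigma_j}q=\|\rho_j\|^2-(\rho_j,W_s*\rho_j)\ge0 .
\]
Replacing $q$ on each $\Sigma_j$ by its average there, we get a bounded nonnegative stationary field $\tilde q$. The integrals of $q$ and $\tilde q$ over $B_R$ differ by $O(R^{d-1})$, so $\langle\tilde q\rangle=\langle q\rangle=0$. Hence each $\rho_j$ is an optimizer. By Lemma \ref{drop}, each $\Sigma_j$ is a closed ball of radius $s$. The set $Y$ of the centers meets every open ball of radius $R_0$.

\emph{Distances.} Let $y,y'\in Y$ with $0<r=|y-y'|\le r_0/2$. The distances between points of the two balls fill the interval $[r-2s,r+2s]$, and $r+2s<r_0-2s$. So this interval is covered by the disjoint intervals $[r'-2s,r'+2s]$, $r'\in D\cup\{0\}$. This forces $r\in D$. Now (i) follows from Proposition \ref{rigid}. \qed

\subsection{Proof of Corollary \ref{penrose}}
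The substitution of $\ff(\lambda\,\cdot)$, $\lambda^dJ(\lambda\,\cdot)$, $\lambda^2\sigma$ for $\ff$, $J$, $\sigma$ preserves the energy density, so it is enough to treat one value of $\sigma$.

We identify $\R^2$ with $\mathbb C$ and set $\zeta=e^{2\pi i/5}$, $\tau=(1+\sqrt5)/2$. Let $z\mapsto z^*$ be the automorphism of $\Z[\zeta]$ with $\zeta^*=\zeta^2$, so that $\tau^*=-1/\tau$. As the $t_i$ we take the arrowed Penrose rhombi with edges $\pm\zeta^j$ and one vertex at the origin. The allowed pairs are those which occur in tilings obeying the arrow rules. We use the following consequence of de Bruijn's classification of these tilings \cite{dB}: the difference $z$ of any two vertices lies in $\Z[\zeta]$, and $|z^*|$ is bounded by an absolute constant.

Let $\delta$ be as in Section \ref{scales}. Since $\Z[\zeta]$ is dense in $\mathbb C$, we can choose provisional marks in $\Z[\zeta]$ which are $\delta/2$-dense in each $t_i$. The difference $z$ of two provisional marked points of a legal tiling satisfies $|z^*|\le C$. For $w\in\Z[\zeta]$, the trace $2\operatorname{Re}(\bar wz)+2\operatorname{Re}(\overline{w^*}z^*)$ is an integer. Taking $w=\tau^n\zeta^j$ and $k_j=4\pi\tau^n\zeta^j$, we get
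\[
\dist(k_j\cdot z,2\pi\Z)\le4\pi C\tau^{-n}\le\eps/2
\]
for a fixed large $n$. We now choose the generic marks very close to the provisional ones, and then $s$ very small. By Theorem \ref{tilings}(i), any two points $x,x'$ of $\supp\rho$ satisfy $|e^{ik\cdot(x-x')}-1|\le\eps$ for the ten vectors $k=\pm Qk_j$. By \eqref{neutral} with $f=\omega$, the average of $\rho$ over $B_R$ tends to $\br$. This proves \eqref{bragg}.

If $h$ is a period of $\ff$, then \eqref{bragg} forces $Qk_j\cdot h\in2\pi\Z$ for all $j$. Since $k_{j-1}+k_{j+1}=k_j/\tau$ and $\tau$ is irrational, all these numbers vanish. Thus $h=0$. \qed

\section{Generic kernels: Absence of crystals}\label{GEN}

\subsection{Assumptions and statements}
We fix $d,\sigma,m$ as in (H0), one of the potentials \eqref{pot}, and an exponent $\beta$ such that
\begin{description}
\item[(H3)] $0\le\beta<(5-d)/2$.
\end{description}
Let $X_\beta$ be the set of kernels satisfying (H1) for which
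\[
\|J\|_\beta=\int\bigl(|J|+|\nabla J|\bigr)(1+|x|)^\beta dx<\infty .
\]
It is a complete metric space, and (H2) defines an open subset of it.

\begin{definition}
A state is \emph{crystalline} if some finitely generated subgroup of $\rd$ contains an unbounded set of its Bragg peaks.
\end{definition}

This notion is wide: it allows an arbitrary amount of diffuse scattering.

\begin{theorem}\label{generic}
Let (H0) and (H3) hold. There is a dense $G_\delta$ subset of $X_\beta$ such that, for every $J$ in it, no ground state is crystalline. If $F=F_q$, then for these kernels no inhomogeneous ground state is periodic or quasiperiodic.
\end{theorem}

\begin{remark}
The homogeneous state is not a ground state if $F''(m)+L(k)<0$ for some $k$. If $F=F_q$ and $3m^2<1$, this condition and (H2) define an open subset of $X_\beta$. It is nonempty, as one sees by concentrating a given kernel near the origin. For a generic kernel in this subset, ground states exist and none of them is periodic or quasiperiodic.
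\end{remark}

The idea is as follows. The squared radii of the Bragg peaks of a crystal satisfy rational linear relations, which survive any strain. So, if enough low peaks stay in place, then the high peaks cannot move. A slow shear of small amplitude, instead, hardly affects the low peaks and destroys the high ones. We will perturb the kernel so as to reward exactly this behavior.

\subsection{Slow shears}
We denote the Bessel functions by $\bj_l$. From $e^{it\sin\vartheta}=\sum_l\bj_l(t)e^{il\vartheta}$ we have
\begin{equation}\label{bessel}
\sum_l\bj_l(t)^2=1,\qquad\sum_ll^2\,\bj_l(t)^2=\frac{t^2}2,\qquad\bj_0(t)^2\ge1-\frac{t^2}2 .
\end{equation}
Let $(b,p)$ be a uniformly distributed orthonormal pair in $\rd$ and let $\vartheta$ be uniform on $[0,2\pi)$, independent of each other and of $\ff$. Since $\bj_0$ vanishes at infinity,
\[
h(t):=\E\,\bj_0(tb_1)^2\to0\qquad\text{as }t\to\infty,
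\]
where $b_1$ is the first component of $b$. Given a state $\PP$, $A>0$ and $\delta\in(0,1)$, let $\PP^\delta$ be the law of
\[
x\mapsto\ff(x+\xi(x)),\qquad\xi(x)=Ab\sin(\delta p\cdot x+\vartheta).
\]

\begin{lemma}\label{shear}
$\PP^\delta$ is a state, and its spectral measure $\nu^\delta$ is given by
\begin{equation}\label{spec}
\int f\,d\nu^\delta=\int\E\sum_l\bj_l(Ak\cdot b)^2f(k+l\delta p)\,d\nu(k),\qquad f\ge0 .
\end{equation}
If $J\in C^2$ and $\int(1+|k|^{-2})\,d\nu\le C_0$, then
\[
\EE_J(\PP^\delta)\le\EE_J(\PP)+C_0A^2\delta^2\bigl(\sigma+[J]\bigr),\qquad[J]:=\int|y|^2\sup_{|z|\le2A}|D^2J(y+z)|\,dy .
\]
\end{lemma}

\begin{proof}
The fields $\ff$ and $\xi$ are stationary and independent. Hence $\PP^\delta$ is a state with the same value of $\langle F(\ff)\rangle$. Its covariance is $\E\,\Gamma(y+z(y))$, where $z(y)=\xi(y)-\xi(0)$. Expanding $e^{ik\cdot\xi}$ and averaging over $\vartheta$ gives \eqref{spec}.

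Since $b\cdot p=0$, the map $y\mapsto y+z(y)$ preserves volume and has inverse $y\mapsto y-z(y)$. Thus
\[
\int\hat J\,d\nu^\delta=\int\E\,J(y-z(y))\,\Gamma(y)\,dy .
\]
We have $\E z(y)=0$, $|z(y)|\le A\min\{2,\delta|y|\}$ and $|\Gamma|\le C_0$. By Taylor's formula, the last integral differs from $\int\hat J\,d\nu$ by at most $C_0A^2\delta^2[J]$.

For the Coulomb term, fix $k\ne0$, $b$, $p$ and let $u=e^{ik\cdot(x+\xi(x))}$. Since $(D\xi)^2=0$ and $(D\xi)k$ is divergence free,
\[
u=\operatorname{div}Z,\qquad Z=-i|k|^{-2}u\,(I-D\xi)k .
\]
As $D\xi$ has zero average, the average of $|Z|^2$ is at most $(1+A^2\delta^2)|k|^{-2}$. By Parseval's identity this bounds $\sum_l\bj_l(Ak\cdot b)^2|k+l\delta p|^{-2}$. We conclude by \eqref{spec}.
\end{proof}

\subsection{Proof of Theorem \ref{generic}}
We denote by $\bar\nu$ the image of $\nu$ under $k\mapsto|k|$.

\subsubsection{Countably many types of crystals}
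A \emph{type} $\mathsf t$ consists of positive integers $n,C_0$, rational numbers $q_1,\dots,q_n$, positive rational numbers $A,w_0,\dots,w_n$, and disjoint compact intervals $I_0,\dots,I_n\subset(0,\infty)$ with rational endpoints, such that
\begin{equation}\label{type1}
A^2\sum_{j=1}^n(\max I_j)^2\le\frac18,\qquad h(Ar)\le\frac19\quad\text{for }r\in I_0 .
\end{equation}
We say that a state of finite energy has type $\mathsf t$ if there are radii $r_0,\dots,r_n$ with $[r_j-1/C_0,r_j+1/C_0]\subset I_j$ such that
\begin{gather}
r_0^2=\sum_{j=1}^nq_jr_j^2,\qquad w_j\le\bar\nu\{r_j\}\le\bar\nu(I_j)\le\Bigl(1+\frac1{8n}\Bigr)w_j\quad(0\le j\le n),\label{type2}\\
\int(1+|k|^{-2})\,d\nu\le C_0,\qquad\bar\nu((C_0,\infty))\le\frac{w_0}8 .\label{type3}
\end{gather}
This property does not depend on $J$.

Every crystalline state of finite energy has some type. Indeed, the squared lengths of the elements of a finitely generated group span a finite-dimensional vector space over $\mathbb Q$. Among the radii of the Bragg peaks in the group, we choose distinct $r_1,\dots,r_n$ whose squares span the squares of all of them. We choose small intervals $I_j$ and weights $w_j$ for $j\ge1$, and then a small $A$. Since the peaks are unbounded and $h$ vanishes at infinity, we can next choose $r_0$, $I_0$, $w_0$ and the $q_j$. Finally we take $C_0$ large.

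There are countably many types. By Baire's theorem, the first assertion follows if, for each $\mathsf t$, the set $\mathcal B_{\mathsf t}$ of kernels having a ground state of type $\mathsf t$ is nowhere dense.

Suppose instead that $\mathcal B_{\mathsf t}$ is dense in a nonempty open set $\mathcal U\subset X_\beta$. Let $e_{\mathsf t}(J)\ge e(J)$ be the infimum of $\EE_J$ over the states of type $\mathsf t$. By \eqref{type3}, $e_{\mathsf t}$ is continuous. The function $e$ is upper semicontinuous, and it equals $e_{\mathsf t}$ on $\mathcal B_{\mathsf t}$. Hence
\begin{equation}\label{equal}
e=e_{\mathsf t}\qquad\text{on }\mathcal U .
\end{equation}

\subsubsection{A function separating sheared states from crystals}
Let $\chi\in C_c^\infty((-1,1))$, with $0\le\chi\le1$ and $\chi=1$ on $[-\frac12,\frac12]$. Given a state $\PP$ of type $\mathsf t$ with radii $r_j$, we set
\[
\psi(r)=\frac1{w_0}\chi\Bigl(\frac{r-r_0}{\eps\delta}\Bigr)-\sum_{j=1}^n\frac1{w_j}\chi\Bigl(\frac{r-r_j}{\kappa\delta}\Bigr).
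\]
We claim that there are $\eps,\kappa,\delta_0\in(0,1)$, depending only on $\mathsf t$, such that for $\delta<\delta_0$
\begin{align}
\int\psi\,d\bar\nu^\delta&\le\frac58-n,\label{upper}\\
\int\psi\,d\bar\nu'&\ge\frac78-n\qquad\text{for every state $\PP'$ of type $\mathsf t$}.\label{lower}
\end{align}
Here the shear has the amplitude $A$ prescribed by the type.

We first prove \eqref{upper}. Keeping only $l=0$ and $|k|=r_j$ in \eqref{spec}, and using \eqref{bessel}, we have $\bar\nu^\delta\{r_j\}\ge(1-A^2r_j^2)w_j$. By \eqref{type1}, the negative terms of $\psi$ contribute at most $\frac18-n$. For the positive term we split \eqref{spec} into four parts, each contributing at most $\frac18$.

For the part $|k|>C_0$ this follows from \eqref{type3}. The part $|k|\le C_0$, $|l|>l_0$ contributes at most $A^2C_0^3/(w_0l_0^2)$ by \eqref{bessel}, and we fix $l_0$ accordingly. If $(l_0+1)\delta_0\le1/C_0$, the remaining terms vanish unless $|k|\in I_0$. The part $l=0$ then contributes at most $\frac98\cdot\frac19$, by \eqref{type1} and \eqref{type2}. Finally, for $0<|l|\le l_0$, the condition $\bigl||k+l\delta p|-r_0\bigr|\le\eps\delta$ confines $k\cdot p$ to an interval of length at most $2r_0\eps$. This event has probability at most $C\sqrt\eps$. So the last part contributes at most $Cl_0\sqrt\eps$, and we fix $\eps$ accordingly. This proves \eqref{upper}.

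Let now $\PP'$ have type $\mathsf t$, with radii $r_j'$. By the linear relation in \eqref{type2}, we can fix $\kappa$ so that
\[
|r_j'-r_j|\le\kappa\delta\ \text{ for all }j\ge1\qquad\Longrightarrow\qquad|r_0'-r_0|\le\eps\delta/2 .
\]
The $j$-th negative term of $\psi$ is supported in $I_j$, so it contributes at least $-1-\frac1{8n}$. If the above premise holds, the positive term contributes at least $1$. If it fails for some $j$, then the $j$-th term misses the atom at $r_j'$ and contributes at least $-\frac1{8n}$. In both cases \eqref{lower} follows.

\subsubsection{The perturbed kernel}
Let $\Psi$ be the radial Schwartz function with $\hat\Psi(k)=\psi(|k|)$. The function $(1-\delta^2\Delta)^2\hat\Psi$ is radial, bounded uniformly in $\delta$, and supported where $|k|$ is within $\delta$ of some $r_j$. The Fourier transform of the surface measure of the unit sphere and its gradient are $O((1+|x|)^{-(d-1)/2})$. Integrating in polar coordinates, we get
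\[
|\Psi|+|\nabla\Psi|\le\Theta_\delta(x):=C_1\delta\,(1+|x|^2)^{-(d-1)/4}(1+\delta^2|x|^2)^{-2},
\]
where $C_1$ depends on $\mathsf t$ but not on $\PP$ or $\delta$. Also $|D^i\Theta_\delta|\le C(1+|x|)^{-i}\Theta_\delta$ for $i=1,2$. Therefore
\[
\|\Psi\|_\beta+\|\Theta_\delta\|_\beta+[\Theta_\delta]\le C\delta^{-(d-1)/2-\beta}.
\]
By (H3) we can fix $\gamma$ with $(d-1)/2+\beta<\gamma<2$. We take $J_0\in\mathcal U\cap C_c^\infty$ and set
\[
J_\delta=J_0+\delta^\gamma\Theta_\delta .
\]
For small $\delta$ we have $J_\delta\in\mathcal U$ and $[J_\delta]\le C$. By \eqref{equal} there is a state $\PP$ of type $\mathsf t$ with $\EE_{J_\delta}(\PP)\le e(J_\delta)+\delta^2$. With the function $\Psi$ associated with this state, we put
\[
J_\delta'=J_\delta-\delta^\gamma\Psi .
\]
This kernel is nonnegative, and it lies in $\mathcal U$ for small $\delta$. Since $\hat\Psi(0)=0$, we have $\EE_{J'_\delta}=\EE_{J_\delta}+\frac12\delta^\gamma\int\psi\,d\bar\nu$. Using \eqref{equal} and \eqref{lower} on one side, and Lemma \ref{shear} and \eqref{upper} on the other, we find
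\[
e(J_\delta)+\frac{\delta^\gamma}2\Bigl(\frac78-n\Bigr)\le e(J_\delta')\le\EE_{J_\delta'}(\PP^\delta)\le e(J_\delta)+C\delta^2+\frac{\delta^\gamma}2\Bigl(\frac58-n\Bigr).
\]
Thus $\delta^\gamma\le8C\delta^2$ for all small $\delta$, which is impossible. This proves the first assertion.

\subsubsection{Quasiperiodic ground states are crystalline}
Let $F=F_q$ and let $\ff=U(\theta+\mathsf Kx)$ define an inhomogeneous ground state. Its Bragg peaks are the vectors $k_n=\mathsf K^Tn$ with $n\in\Z^N\setminus\{0\}$ and $\hat U(n)\ne0$. They lie in a finitely generated group, so we only need to show that they are unbounded.

Otherwise, let $R\in(0,\infty)$ be the supremum of their lengths. If $|k_n|>R$, adding $t\cos(n\cdot\theta)$ or $t\sin(n\cdot\theta)$ to $U$ changes $\int L\,d\nu$ by $O(t^2)$. By minimality, the $n$-th Fourier coefficient of $F_q'(U)=U^3-U$ vanishes, and hence so does that of $U^3$. It follows that, for almost every $\theta$, both $\ff$ and $\ff^3$ are tempered distributions with Fourier transform supported in $\overline{B_R}$. By the Paley-Wiener-Schwartz theorem, $\ff$ extends to an entire function and
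\[
|\ff(z)|^3\le C(1+|z|)^Ce^{R|\operatorname{Im}z|},\qquad z\in\mathbb C^d .
\]
By the same theorem, $\hat\ff$ is then supported in $\overline{B_{R/3}}$. So $\nu$ is supported in $\overline{B_{R/3}}$, against the definition of $R$. \qed

\end{document}
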